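# Rado's Criterion for Pythagorean Triples and Related Conics via Entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Heule, Kullmann and Marek proved that every two-colouring of ℕ contains a monochromatic Pythagorean triple. We treat any number of colours, and all nondegenerate ternary quadratic equations with two square discriminants. We determine exactly which of them are partition regular and which are density regular. In the regular cases, a positive proportion of all primitive solutions have a monochromatic multiple. In particular, Rado's criterion holds for $a^2x^2+b^2y^2=c^2z^2$, and every multiplicatively dense set contains a nontrivial solution of $9x^2+16y^2=25z^2$. Assuming a two-point conjecture of Frantzikinakis, Klurman and Moreira, one square discriminant suffices, which covers $x^2+2y^2=z^2$.

## 1 Introduction

Entropy limits the number of correlations that a family of random variables can carry. In this paper it is applied to Ramsey theory. An equation is *partition regular* if every finite colouring of ℕ has a monochromatic solution in distinct integers. Rado [18], extending theorems of Schur and van der Waerden, settled the linear case. For $x^2+y^2=z^2$, Heule, Kullmann and Marek [14] showed by SAT solving that two colours on $\{1,\dots,7825\}$ force a monochromatic solution. They conjectured that such a threshold $\mathrm{Ptn}(k)$ exists for any number $k$ of colours. We do two things:

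1. We classify the regular equations in a family that contains the Pythagorean equation, and find monochromatic solutions in abundance.
2. We develop an entropy method that reduces triple correlations along a conic to pair correlations.

Let $F=a_1x^2+a_2y^2+a_3z^2+b_1yz+b_2xz+b_3xy$ have integer coefficients, and put $\Delta_i=b_i^2-4a_ja_k$ for $\{i,j,k\}=\{1,2,3\}$. Call $F$ *admissible* if it is nonsingular and all $a_i$ and $\Delta_i$ are nonzero. It is *diagonal* if all $b_i$ vanish. *Rado's condition* says that $F$ vanishes at one of $(1,1,0)$, $(1,0,1)$, $(0,1,1)$, $(1,1,1)$.

There are $O(H)$ primitive solutions of $F=0$ in $[1,H]^3$. Call $S\subseteq\mathbb N$ *rich* if, for some $c>0$ and all large $H$, at least $cH$ of them have a multiple in $S^3$. Call $S$ *multiplicatively dense* if it has positive upper density along some Følner sequence of $(\mathbb N,\times)$.

**Theorem 1.** *Let $F$ be admissible, with at least two of the $\Delta_i$ perfect squares.*

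*(a) If $F$ satisfies Rado's condition, every finite colouring of ℕ has a rich colour class. Otherwise some finite colouring has no monochromatic solution.*

*(b) If $F(1,1,1)=0$, or if $F$ is not diagonal and satisfies Rado's condition, every multiplicatively dense set is rich. Otherwise some multiplicatively dense set contains no solution.*

The second square discriminant is needed only for an estimate on pairs. Without it, that estimate is a special case of [8, Conjecture 2]. The terms are defined in Section 2.

**Conjecture 1.** *Let $q,q'$ be nonproportional irreducible integral binary quadratic forms, positive on $\mathbb N^2$. If a character $\chi$ is not both $q$-pretentious and $q'$-pretentious, then for all $M\ge1$ and $a,b\ge0$,*
$$\mathbb E_{m,n\le N}\,\chi\big((q/q')(Mm+a,Mn+b)\big)\to0 .$$

**Theorem 2.** *If Conjecture 1 holds, then Theorem 1 holds whenever at least one $\Delta_i$ is a square.*

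Frantzikinakis and Host [6], and then Frantzikinakis, Klurman and Moreira [7, 8], found solutions with two of the three variables in one colour. Triples were obtained for colourings by multiplicative functions [7, 2] and for pretentious systems [9]. Leng [17] gave an analytic proof of the two-colour Pythagorean case. The survey [5] conjectures Rado's criterion for all equations $ax^2+by^2=cz^2$.

Our treatment of pairs follows these papers. In particular, forcing a random highly composite divisor into a form is an idea from [7, 9, 17]. The new ingredients are Proposition 1 and the shuffling of Section 5.3, which show that one variable matters only through nilsequences. Proposition 2 then discards all nilsequences except the phases $e(\alpha n^2)$.

## 2 Preliminaries

**Systems.** Let $\Gamma=(\mathbb Q_{>0},\times)$, and let $\ell$ always denote a prime. Let $O_P$ be the set of $a/b\in\Gamma$ with $a\equiv b\equiv1\pmod{P!}$ and $|a/b-1|<1/P$. We write $\rho\to1$ if $\rho$ eventually lies in every $O_P$.

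A *system* is a measure-preserving action $(T_\rho)$ of $\Gamma$ on a standard probability space $(X,\mu)$. We write $T_\rho f=f\circ T_\rho$ and give $X$ a compact metric topology. For measures on powers of $X$ with marginals $\mu$, the integral of a finite product of bounded functions of single coordinates is weakly continuous. Limits that need not exist are taken along a fixed nonprincipal ultrafilter.

A *$(P,P')$-multiplier* is the random integer $\prod_{P<\ell\le P'}\ell^{e_\ell}$, where the $e_\ell$ are independent and uniform in $\{1,\dots,P'\}$.

**Nilsequences.** In a nilmanifold $Y=G/\Lambda$, the group $G$ is connected and simply connected, with a rational filtration. A *horizontal character* is a continuous homomorphism $G\to\mathbb R$ mapping $\Lambda$ into $\mathbb Z$. We use ultralimits as in [13] and suppress standard parts. Thus $N$ is an unbounded limit integer. A *nilsequence* is $\phi(\gamma(n)\Lambda)$, with $\phi\in C(Y)$ standard and $\gamma$ a limit polynomial sequence. We need three theorems.

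- **(N1)** [13] A bounded limit sequence on $[N]$ that is orthogonal to all nilsequences has all Gowers norms zero.
- **(N2)** [11] Let $c_i$ be bounded sequences, where $c_1$ has all Gowers norms zero. Let $L_i$ be linear forms, with $L_1$ proportional to no other. Then the sum of $\prod_i c_i(L_i(v))$ over a fixed lattice coset, in a convex subset of $[-N,N]^2$, is $o(N^2)$.
- **(N3)** [12] On $[N]^t$ we can factor $\gamma=\gamma_{\rm sm}\gamma'\gamma_{\rm rat}$ into polynomial sequences. Here $\gamma_{\rm sm}$ is bounded and Lipschitz at scale $N$, and $\gamma_{\rm rat}\Lambda$ is rational with a standard period. The factor $\gamma'$ lies in a connected rational subgroup $H$, and is equidistributed in $H/(H\cap\Lambda)$ on every product of progressions of positive density.

After conjugating by a value of $\gamma_{\rm rat}$, (N3) shows that on each residue class the orbit is a smooth translate of such a *totally equidistributed* orbit.

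Let $W_i={}^*\mathbb R/(\mathbb Q\cdot{}^*\mathbb Z+O(N^{-i}))$, a $\mathbb Q$-vector space. A real limit polynomial is *major* on $[N]$ if its coefficient of degree $i$ vanishes in $W_i$ for every $i\ge1$. This property is unchanged on passing to a progression of positive density. A horizontal character is major along $\gamma$ exactly when it annihilates $H$.

**Characters.** A *character* is a homomorphism $\chi:\Gamma\to S^1$. It is *elementary* if $\chi(\ell)=\psi(\ell)\ell^{it}$ for all but finitely many $\ell$, where $\psi$ is a Dirichlet character and $t$ is real. In that case $\chi(\rho)\to1$ as $\rho\to1$. It is *$q$-pretentious* if $\sum|\chi(\ell)-\chi_0(\ell)|^2/\ell<\infty$ for some elementary $\chi_0$, the sum being over those $\ell$ for which $q$ splits over $\mathbb Q_\ell$.

The next two lemmas are essentially in [6, 7, 8].

**Lemma 1.** *Let $q,q'$ be coprime squarefree rational binary quadratic forms, with $q$ split over $\mathbb Q$. Let $\mathcal R$ be a bounded convex region on which both are positive. If $\chi$ is not $q$-pretentious, the sum of $\chi(q(v)/q'(v))$ over a fixed lattice coset in $N\mathcal R$ is $o(N^2)$.*

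*Proof.* By [4], $\chi$ has mean zero on every progression. By [6, Theorem 2.5], its Gowers norms therefore tend to zero. If $q'$ splits, apply (N2).

Otherwise scale $q'$ to be integral, with discriminant $\Delta$. By Weber's theorem, the primes $\ell=\alpha^2-\Delta\beta^2$ have divergent reciprocal sum. After adjusting by units, each gives an integer matrix $\pi_\ell$ with determinant $\ell$, entries $O(\sqrt\ell)$, and $q'\circ\pi_\ell=\ell q'$. Take finitely many, with reciprocal sum $S$. Let $c(v)$ equal $\chi(q(v))$ on the summation set and $0$ elsewhere. The events $v\in\pi_\ell\mathbb Z^2$ are asymptotically independent, so our sum equals
$$S^{-1}\sum_v\bar\chi(q'(v))\sum_\ell\bar\chi(\ell)c(\pi_\ell v)+O(N^2/\sqrt S).$$
Apply Cauchy–Schwarz on each block $\ell\in[Y,2Y)$. After we discard finitely many primes, $q\circ\pi_\ell$ and $q\circ\pi_{\ell'}$ are coprime for $\ell\neq\ell'$, so (N2) removes the off-diagonal terms. The block contributes $O(N^2/\sqrt Y)$. Sum over the blocks and let $S\to\infty$. ∎

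**Lemma 2.** *Let $L$ be an irreducible integral form of degree 1 or 2. Let $|\vartheta_\ell|\le\pi$, with $\sum\vartheta_\ell^2/\ell<\infty$ over the primes at which $L$ has a root. For uniform $v\in[N]^2$, the sum $\sum_{\ell>M}\vartheta_\ell\operatorname{ord}_\ell L(v)$ differs from a constant $c_{M,N}$ by $o(1)$ in probability, as $N\to\infty$ and then $M\to\infty$.*

*Proof.* Outside an event of probability $O(1/M)+o(1)$, no prime $\ell>M$ divides $v$, and no $\ell\in(M,N^{1/10}]$ divides $L(v)$ twice. For $\ell\le N^{1/10}$, the events $\ell\mid L(v)$ have probability $O(1/\ell)$ and covariances $O(\ell\ell'/N)$, so Chebyshev's inequality applies. Only boundedly many larger primes divide $L(v)$. Each does so with probability $O(1/\ell)$, because in the quadratic case a nonzero $v$ with $\ell\mid L(v)$ lies in one of two lattices of index $\ell$ and has length $\gg\sqrt\ell$. Their contribution is therefore $o(1)$ in mean square. ∎

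**Entropy.** Let a countable abelian group $\mathsf U$ act on $(\Omega,\nu)$, preserving $\nu$. A finite-valued $Z$ has entropy rate $\lim|S|^{-1}H((Z\circ\mathsf u)_{\mathsf u\in S})$ along Følner sets $S$. The sets of rate zero form the *Pinsker algebra* $\Pi$. For a finite indexed family $\mathcal A$ of finite-valued variables, put
$$C(\mathcal A)=\sum_{Z\in\mathcal A}H(Z\mid\Pi)-H(\mathcal A\mid\Pi).$$
Submodularity of entropy gives
$$C(\mathcal A\cup\mathcal A')\ge C(\mathcal A)+C(\mathcal A')-C(\mathcal A\cap\mathcal A').\tag{1}$$
For fixed alphabets, $C\to0$ exactly when the conditional joint law approaches the product of its marginals in mean.

## 3 Proofs of Independence

**Lemma 3.** *Let $|Z|\le1$ be real, and suppose that $\int\prod_{\mathsf u\in S}Z\circ\m\mathsf u\,d\nu=0$ for all finite nonempty $S\subset\mathsf U$. Then $\mathbb E[Z\mid\Pi]=0$.*

*Proof.* Let $\sigma=\pm1$ be $\Pi$-measurable, and let $|t|\le1/2$. Let $\mathsf p$ be the probability of the observed pattern $(\sigma\circ\mathsf u)_{\mathsf u\in S}$. Bounding the observed term by the sum over all patterns gives
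$$\int\mathsf p\prod_{\mathsf u\in S}\big(1+t(Z\sigma)\circ\mathsf u\big)\le1 .$$
By Jensen's inequality, $\int\log(1+tZ\sigma)$ is at most the entropy rate of $\sigma$, which is zero. Letting $t\to0$ from both sides gives $\int Z\sigma=0$. ∎

The next lemma is a weak form of a theorem of Rudolph and Weiss [19]. We prove it by sampling, in the manner of [15].

**Lemma 4.** *Let $Z$ be finite-valued. If all differences between $\mathsf u_0,\dots,\mathsf u_r$ leave every finite set, then $C(Z\circ\mathsf u_0,\dots,Z\circ\mathsf u_r)\to0$.*

*Proof.* Translate $\mathsf u_0$ to the identity, and let $S_n$ be the $n$-th set of remaining elements. Let $\varphi_n$ be a $\Pi$-measurable sign times a 1-bounded real function of $(Z\circ\mathsf u)_{\mathsf u\in S_n}$. By induction on $r$, it suffices to show that any weak limit $\varphi$ of the $\varphi_n$ is $\Pi$-measurable.

Pass to a subsequence with the $S_n$ disjoint and $\mathbb E_{n\le M}\varphi_n\to\varphi$ in norm. Let $R\subset\mathsf U$ contain each element independently with probability $\eta$. Then $\eta^{-r}\mathbb E_{n\le M}1_{S_n\subset R}\varphi_n$ also tends to $\varphi$ in mean square.

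Let $c$ be a number that is not an atom of $\varphi$. Each translate of $1_{\varphi>c}$ can now be predicted, with arbitrarily small error, from finitely many processes of rate zero and the nearby values of $Z$ on $R$. Its entropy rate is therefore at most $\eta H(Z)$. Let $\eta\to0$. ∎

Let $\mathcal O\subset\mathbb Q(\varepsilon)$ be the ring of rational functions regular at $0$. Put
$$\mathsf a(y)=\begin{pmatrix}1&0\\0&y\end{pmatrix},\qquad \mathsf u(s)=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad\text{so that}\quad\mathsf u(s)\mathsf a(y)=\mathsf a(y)\mathsf u(sy).$$
From now on,
$$\mathsf B=\{\mathsf a(y)\mathsf u(s):y\in1+\varepsilon\mathcal O,\ s\in\varepsilon\mathcal O\},\qquad \mathsf U=\mathsf u(\varepsilon\mathcal O).$$
When $\mathsf B$ acts preserving $\nu$, it preserves $\Pi$, because it normalises $\mathsf U$.

**Proposition 1.** *Let $\mathsf B$ act on $(\Omega,\nu)$, preserving $\nu$. Let $1,y_1,\dots,y_r,s_1,\dots,s_r$ be linearly independent rational functions on a geometrically irreducible curve over $\mathbb Q(\varepsilon)$. Let $\theta$ run through distinct points at which all $\mathsf b_j(\theta)=\mathsf a(y_j(\theta))\mathsf u(s_j(\theta))$ lie in $\mathsf B$. Then, for bounded $Z_j$, every weak limit of $\prod_{j=1}^r Z_j\circ\mathsf b_j(\theta)$ is $\Pi$-measurable.*

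The proof rests on an inequality that resembles the edge-vertex inequalities for factors of IID processes [3].

*Proof.* We may take the $Z_j$ finite-valued. Add an arbitrary finite-valued $Z_0$, with $y_0=1$ and $s_0=0$. It suffices to show that $C((Z_j\circ\mathsf b_j(\theta))_{j=0}^r)\to0$. Suppose this quantity exceeds $\delta>0$ on an infinite set $\Theta$.

*A dense hypergraph.* Fix $K$ and take $\theta_1,\dots,\theta_K\in\Theta$.

- A vertex is a pair $V=(j,\tau)$, with $0\le j\le r$ and $\tau\in\{0,\dots,r\}^K$. It carries $Z_V=Z_j\circ\mathsf a(Y_V)$, where $Y_V=\prod_k y_{\tau_k}(\theta_k)$.
- An edge $e$ consists of a position $l$ and a choice of $\tau_k$ for all $k\ne l$. It contains the $r+1$ vertices $(j,\tau)$ with $\tau_l=j$.

For each incidence put
$$h_{V,e}=t_e+s_j(\theta_l)\prod_{k\ne l}y_{\tau_k}(\theta_k),$$
with a free parameter $t_e\in\varepsilon\mathcal O$. By $\mathsf B$-invariance, $C((Z_V\circ\mathsf u(h_{V,e}))_{V\in e})>\delta$.

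Let $I$ be the set of incidences. As functions of the parameters, the $h_{V,e}$ together with any one $Y_V$ are linearly independent, since the products involved are distinct tensor monomials. As $\Theta$ is Zariski dense, we can move the parameters along a sequence such that $(\mathbf n\cdot h)/Y_V$ leaves every finite set, for all $V$ and all nonzero $\mathbf n\in\mathbb Z^I$.

*Its abelian cover.* Attach the variable $Z_V\circ\mathsf u(\mathbf n\cdot h)$ to the lifted vertex $(V,\mathbf n)$. The lifted edge $(e,\mathbf n)$ consists of the vertices $(V,\mathbf n+\mathbf 1_{V,e})$ for $V\in e$, and it has $C>\delta$. By Lemma 4, a fixed finite set of lifts of a single vertex has $C=o(1)$.

We claim that the vertex set of any fixed family of $m$ lifted edges has $C\ge m\delta-o(1)$. By (1) and induction, it suffices to split the family into two nonempty parts whose common vertices all lie over one $V$. This is trivial if no two edges meet.

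Otherwise, distinct edges $(e,\mathbf n)$ and $(e',\mathbf n')$ meet over some $V$. Then $e\ne e'$, and $\mathbf n,\mathbf n'$ differ in the coordinate $(V,e)$. Split the family according to whether that coordinate equals $\mathbf n_{V,e}$. Edges that meet over any other vertex agree in this coordinate, which proves the claim.

Apply the claim to all lifted edges with $\mathbf n\in[M]^I$, and let $M\to\infty$. Counting edges and vertices gives
$$K(r+1)^{K-1}\delta\le(r+1)^{K+1}\max_jH(Z_j),$$
which fails for large $K$. ∎

## 4 Sated Systems

Fix an admissible $F$. A *model* is a compact metric space $M$ with a continuous $\Gamma$-action. A measurable map $\omega:X\to M$ is *local* if $\mu(\omega\circ T_\rho\ne\rho\omega)\to0$ as $\rho\to1$. We use two kinds of model.

- The *quadratic model* is $\widehat{\mathbb Q}=\operatorname{Hom}(\mathbb Q,\mathbb R/\mathbb Z)$, on which $\rho$ acts as multiplication by $\rho^2$.
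- The *nil-model* of $Y$ consists of the maps $\omega:\mathbb Q\to Y$ such that $k\mapsto\omega(k/d)$ is a polynomial orbit for every $d\in\mathbb N$. The action is $(\rho\omega)(r)=\omega(\rho r)$.

A nil-model is compact because Taylor coefficients can be reduced modulo $\Lambda$. Every polynomial orbit on $\mathbb Z$ extends to a point of it.

We define three invariant σ-algebras.

- $\mathcal L$ consists of the sets $A$ with $\mu(A\triangle T_\rho^{-1}A)\to0$ as $\rho\to1$.
- $\mathcal Q$ is generated by $\mathcal L$ and the local maps to $\widehat{\mathbb Q}$, if $F$ is diagonal. Otherwise $\mathcal Q=\mathcal L$.
- $\mathcal Z$ is generated by the local maps to nil-models.

Then $\mathcal L\subseteq\mathcal Q\subseteq\mathcal Z$. The functions $\phi(\omega_x(1))$, with $\omega$ local and $\phi$ continuous, form a dense subalgebra of $L^1(\mathcal Z)$.

Following Austin [1], call $X$ *sated* if the conditional expectations of its functions on $\mathcal Q$ and on $\mathcal Z$ are unchanged in every extension. Every system has a sated extension. To see this, build a tower whose $n$-th step brings the norm of one conditional expectation within $1/n$ of its supremum over all extensions. Treat each member of a countable dense set of functions from each level infinitely often, for both algebras, and take the inverse limit.

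From now on $X$ is sated. A sequence $\pi_n$ of finitely supported probability measures on ℕ is *locally invariant* if $\limsup_n\|\rho_*\pi_n-\pi_n\|_1\to0$ as $\rho\to1$. One example is a uniform multiple in $[N]$ of a $(P,P')$-multiplier. Here $P$ is fixed, $P'\to\infty$, and $N$ grows fast enough. The same holds with $[N]$ replaced by
$$I_P=\{k\equiv1\ (\mathrm{mod}\ P!):|k/N-1|<1/P\}.$$

**Lemma 5.** *Let $g$ be bounded and let $\pi_n$ be locally invariant. If $\mathbb E[g\mid\mathcal Z]=0$, then for each $Y$ and each $\phi\in C(Y)$,*
$$\int\sup_\gamma\big|\mathbb E_{k\sim\pi_n}g(T_kx)\phi(\gamma(k)\Lambda)\big|\,d\mu\to0 .$$
*If $\mathbb E[g\mid\mathcal Q]=0$, the same holds with the supremum taken over the sequences $e(\alpha k^2)$, where $\alpha=0$ unless $F$ is diagonal.*

*Proof.* Otherwise, along a subsequence, there are measurable choices $m_n(x)$ in the relevant model $M$, and a continuous $\phi$ on $M$, such that
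$$\operatorname{Re}\int\mathbb E_k\,g(T_kx)\phi(k\,m_n(x))\,d\mu\ge\delta .$$
Here we have added to $M$ a circle with trivial action, to absorb the phase.

We use correlated sampling [16]. Take a Poisson process of triples $(b,h,t)\in\Gamma\times[0,1]\times\mathbb R_+$. Let $b(\rho)$ be the first coordinate of the triple of least $t$ with $h<\pi_n(\rho/b)$. Then $\rho/b(\rho)$ has law $\pi_n$, and
$$\mathbb P\big(b(\rho)\ne b(1)\big)\le\|\rho_*\pi_n-\pi_n\|_1.$$
Put $\omega_\rho=(\rho/b(\rho))\,m_n(T_{b(\rho)}x)$. The law of $(x,(\omega_\rho)_\rho)$ is invariant under $(x,(\omega_\rho))\mapsto(T_\sigma x,(\omega_{\sigma\rho}))$. Moreover $\omega_\rho=\rho\omega_1$ whenever $b(\rho)=b(1)$.

A weak limit of these laws is an extension of $X$ in which $\omega_1$ is local and $\int g\,\phi(\omega_1)\ne0$. This contradicts satedness. ∎

**Proposition 2.** *Let $p\in\Gamma^3$ satisfy $F(p)=0$. Let $f_1,g,f_3$ be bounded, with $g$ measurable for $\mathcal Z$ and $\mathbb E[g\mid\mathcal Q]=0$. Then*
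$$\int T_{r_1}f_1\cdot T_{r_2}g\cdot T_{r_3}f_3\,d\mu\to0$$
*as $r\to(1,1,1)$ through nonconstant triples with $F(p_1r_1,p_2r_2,p_3r_3)=0$.*

*Proof.* Take the functions real and 1-bounded, and normalise $r_1=1$. Suppose the integral is at least $\delta>0$ along a sequence of triples. Fix $K$ and $\epsilon>0$.

*The cube.* Given $K$ of these triples $r^1,\dots,r^K$, label each vertex $V$ of the cube $\{1,3\}^K$ by $\rho_V=\prod_jr^j_{V_j}$. Label an edge $e$ in direction $j$ by the same product with $j$-th factor $r_2^j$, and call this $\rho_e$. Its ends are $e^-$, where $V_j=1$, and $e^+$, where $V_j=3$. For an array on the edge set $\mathcal E$, put
$$\|z\|_\square=\max_{\sigma,\sigma'}\mathbb E_e\,z_e\sigma(e^-)\sigma'(e^+),$$
where $\sigma,\sigma'$ range over sign functions. By invariance of $\mu$,
$$\int\|(g(T_{\rho_e}x))_e\|_\square\,d\mu\ge\delta.\tag{2}$$
Let the $K$-tuple run through a sequence, indexed by $n$, along which all $\rho_e\to1$, and which eventually avoids each proper subvariety over $\mathbb Q$.

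*Approximation.* Choose a local map $\omega$ to a nil-model, and a continuous real $|\phi|\le1$, with $\|g-\phi(\omega(1))\|_1\le\epsilon$. Take $N$ to be the ultralimit of $m!+1$, and let $x$ range over the ultrapower of $X$ with its Loeb measure. By locality, uniformly for $k\in I_P$,
$$\int|g(T_{k/N}x)-\phi(\omega_x(k/N))|\le\epsilon+o_{P\to\infty}(1).\tag{3}$$
For each $x$, (N3) gives a totally equidistributed orbit $\gamma(k)\Lambda$ in some $G/\Lambda$, and a continuous $|\phi'|\le1$, such that
$$\sup_{k\in I_P}|\phi(\omega_x(k/N))-\phi'(\gamma(k)\Lambda)|\to0\qquad(P\to\infty).$$

For a horizontal character $\eta$, let $c_i(\eta)\in W_i$ be the class of the degree $i$ coefficient of $\eta\circ\gamma$. These classes all vanish only for $\eta=0$. If $F$ is diagonal, let $\Xi=\{\eta:c_i(\eta)=0\text{ for all }i\ne2\}$. Otherwise let $\Xi=0$. Let $G_0$ be the common kernel of $\Xi$, and let $\phi_1$ be the average of $\phi'$ over $G_0$-orbits.

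*The part $\phi_1$ is small.* Let $\pi_P$ be the law of a uniform multiple in $I_P$ of a $(P,P')$-multiplier. By Lemma 5 we can choose $P'=P'(P)$ so that, for almost every $x$,
$$\sup_\alpha|\mathbb E_{k\sim\pi_P}g(T_{k/N}x)e(\alpha k^2)|\to0,$$
with $\alpha$ as in that lemma.

The function $\phi_1$ is a uniform limit of combinations of $e(\eta)$ with $\eta\in\Xi$. On $I_P$, each $e(\eta(\gamma(k)))$ is uniformly within $o(1)$ of a constant times some $e(\alpha k^2)$. Hence
$$\|\phi_1\|_2^2=\int\phi'\phi_1\le\beta(x):=\liminf_P\mathbb E_{k\sim\pi_P}|g(T_{k/N}x)-\phi(\omega_x(k/N))|.$$
By (3) and Fatou's lemma, $\int\beta\le\epsilon$.

*The remainder is independent across edges.* Let $P=P(n)\to\infty$ so slowly that all $\rho_e\in O_{3P}$. Choose a common denominator of the $\rho_e$ that is $1$ modulo $(3P)!$, and let $k$ be uniform among its multiples in $I_{3P}$. Then $k\rho_e\in I_P$. We claim that any weak limit $\varsigma$ of the laws of $(\gamma(k\rho_e)\Lambda)_e$ is $G_0^{\mathcal E}$-invariant.

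The $i$-th powers of $r_1,r_2,r_3$ are linearly independent on the conic, unless $i=2$ and $F$ is diagonal. Indeed, a linear relation defines either an irreducible Fermat curve or a union of lines. So the functions $\rho_e^i$ are linearly independent outside this case. In the exceptional case, the $\rho_V^2$ are independent and $\rho_e^2=\sum_{V\in e}w_{e,V}\rho_V^2$, with nonzero rational $w_{e,V}$.

Call a tuple $(\eta_e)$ *allowed* if all $\eta_e\in\Xi$ and, in the diagonal case, $\sum_{e\ni V}w_{e,V}\eta_e=0$ for every $V$. For any other tuple, some $\sum_e\rho_e^ic_i(\eta_e)$ is nonzero for all large $n$. So $\sum_e\eta_e(\gamma(k\rho_e))$ is not major.

By countable saturation, there is a single limit polynomial sequence in $G^{\mathcal E}$ with distribution $\varsigma$, along which only allowed tuples are major. Apply (N3) to it. The resulting subgroup $H$ is annihilated only by allowed tuples. So, modulo commutators, its Lie algebra contains that of $G_0^{\mathcal E}$. In the non-diagonal case this gives $H=G^{\mathcal E}$.

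In the diagonal case, the Lie algebra also contains, modulo commutators, every vector $(w_{e,V}\mathsf X)_{e\ni V}$ supported on the star of a vertex. The stars of $e^-$ and $e^+$ meet only in $e$. As in [10], iterated brackets of such vectors give any bracket of length $s\ge2$ in the single coordinate $e$, modulo brackets of length $s+1$. Downward induction on $s$ shows that $H\supseteq[G,G]^{\mathcal E}$, and so $H\supseteq G_0^{\mathcal E}$. This subgroup is normal, so the claim follows.

*Conclusion.* Under $\varsigma$, conditionally on the $G_0$-orbits, the values of $\phi'-\phi_1$ on the edges are independent, centred and bounded by 2. There are $K2^{K-1}$ edges and $2^{2^{K+1}}$ choices of signs. By Hoeffding's inequality, the expected norm $\|\cdot\|_\square$ of this array is at most $5/\sqrt K$.

The marginals of $\varsigma$ are Haar measure. Therefore, almost everywhere,
$$\limsup_n\mathbb E_k\|(\phi(\omega_x(k\rho_e/N)))_e\|_\square\le\sqrt{\beta(x)}+5/\sqrt K.$$
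Integrating, and using (2) and (3), gives $\delta\le\epsilon+\sqrt\epsilon+5/\sqrt K$. This is false for small $\epsilon$ and large $K$. ∎

## 5 Solving the Triples Problem

The solution has five phases: encode, seed, shuffle, reduce and count. Encoding turns the colouring into a system. The seed is a random solution with good pair statistics. Shuffling it controls one variable in triple correlations. Reduction brings the problem down to a compact abelian group, and there we count.

Assume the hypotheses of Theorem 1 or Theorem 2, together with Rado's condition. After permuting the variables, $\Delta_2$ is a square and $F$ vanishes at $(1,1,1)$ or at $(1,0,1)$. Note that $F(1,0,1)=0$ already forces $\Delta_2$ to be a square.

### 5.1 Encode

We need a system and a set $A$ with $\mu(A)>0$, with the following property. Whenever $\mu(\bigcap_iT_{r_i}^{-1}A)>0$, some dilate of $(r_1,r_2,r_3)$ lies in the given dense set, or in one fixed colour class.

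For a dense set, take a weak limit of its Følner averages in $\{0,1\}^\Gamma$.

For a colouring, extend it to $\Gamma$ and take a limit point of its dilates by $n!$. Choose a minimal subshift in the orbit closure of this point, an invariant measure on it, and a colour that occurs. Let $A$ be the set of points with that colour at $1$. By minimality, after clearing denominators,
$$X=\bigcup_{i\le L}T_i^{-1}A\qquad\text{for some }L.\tag{4}$$

In both cases, pass to a sated extension.

Let $\Gamma_{ij}$ be generated by the primes that are not inert in both $\mathbb Q(\sqrt{\Delta_i})$ and $\mathbb Q(\sqrt{\Delta_j})$. No prime is inert in $\mathbb Q$. Define $\mathcal L_{ij}$ like $\mathcal L$, but with $\rho\to1$ inside $\Gamma_{ij}$. Then $\mathcal L_{12}=\mathcal L_{23}=\mathcal L$. Write $\mathcal L^+=\mathcal L_{13}$. In the setting of Theorem 1, we have $\mathcal L^+=\mathcal L$ as well.

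### 5.2 Seed

Fix a solution $p\in\Gamma^3$. Parametrise $F(p_1r_1,p_2r_2,p_3r_3)=0$ by rational binary quadratic forms $Q_1,Q_2,Q_3$. By admissibility they have six distinct roots, and $Q_i$ splits over $\mathbb Q(\sqrt{\Delta_i})$. Choose coordinates with $Q_2=mn$ and all $Q_i(1,1)=1$.

Only finitely many inert primes occur in the primitive values of a form. Hence, for fixed $c\in\Gamma$, any value of $cQ_i/Q_j$ that is close enough to $1$ lies in $\Gamma_{ij}$.

List the primitive irreducible integral binary forms of degree 1 or 2, up to sign, as $L_1,L_2,\dots$. Take parameters
$$P<R<P_1<\dots<P_{R+1}<N.$$
For each $j\le R$, independently draw a $(P_j,P_{j+1})$-multiplier $\prod\ell^{e_\ell}$. At each of its primes for which $L_j$ has a primitive linear factor over $\mathbb Z_\ell$, fix one such factor, and require its value at $v$ to be divisible by $\ell^{e_\ell}$. We call these the *conditions of level $j$*.

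Subject to all these conditions, draw $v=(m,n)\equiv(1,1)\pmod{P!}$ uniformly from the parallelogram spanned by $N(P+1,P)$ and $N(P,P+1)$. Limits are taken in the order $N,P_{R+1},\dots,P_1,R,P$. The parameter $N$ runs through an arbitrary prescribed sequence tending to infinity.

Let $\mathsf G$ be the kernel of $\mathrm{PGL}_2(\mathcal O)\to\mathrm{PGL}_2(\mathbb Q)$. It acts on forms by $q\mathsf g=q\circ\mathsf g/\det\mathsf g$. Let $\Omega$ be the power of $X$ indexed by $\bigcup_iQ_i\mathsf G$, with the action $(\mathsf g\xi)_q=\xi_{q\mathsf g}$.

Evaluate forms at $\varepsilon=P!/(1+P!^2)$, which tends to $0$ in $\mathbb R$ and in every $\mathbb Q_\ell$. For each index $q$, we then have $q(v)/mn\to1$ uniformly as $P\to\infty$. Let $\nu_0$ be the limit law of
$$\xi=(T_{q(v)/mn}\,x)_q,\qquad x\sim\mu .$$

**Lemma 6.** *Let $\mathsf g\in\mathsf G$ and $i\ne j$. For bounded $f,f'$,*
$$\int f(\xi_{Q_i\mathsf g})f'(\xi_{Q_j\mathsf g})\,d\nu_0=\int\mathbb E[f\mid\mathcal L_{ij}]\,\mathbb E[f'\mid\mathcal L_{ij}]\,d\mu.$$

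*Proof.* Let $q,q'$ be the two forms. By the spectral theorem, we must study $\mathbb E_v\chi(q(v)/q'(v))$. Call $\chi$ *good* if $\chi(\rho)\to1$ as $\rho\to1$ in $\Gamma_{ij}$. For good $\chi$, the average tends to $1$ as $P\to\infty$, uniformly in the other parameters.

Now fix a large $P$, and let $\chi$ not be good. By Lemma 1, or by Conjecture 1 if neither form splits, the average tends to $0$ with $N$ unless $\chi$ is pretentious for both forms. We apply the conjecture in the coordinates of the parallelogram.

In the remaining case, a single elementary $\chi_0$ serves for both forms. Indeed, the two candidates are close on the primes that split in both fields. By the prime number theorem in progressions, they differ by a product of the two quadratic characters. Each candidate can be multiplied by its own quadratic character at no cost.

Put $\chi'=\chi/\chi_0$. Since $\chi$ is not good, $\chi'(\ell)\neq1$ for infinitely many $\ell$ at which one of the forms splits, say $q$. Let $L_k$ be a factor of $q$, and take such a large $\ell$ in $(P_k,P_{k+1}]$.

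By Lemma 2, the primes beyond a large cutoff contribute an almost constant factor to $\chi'(q/q')$. By the Chinese remainder theorem, the contribution of $\ell$ is asymptotically independent of those of the other small primes and of $\chi_0(q/q')$. With probability $1-1/\ell$ we have $\ell\nmid v$. In that case $\operatorname{ord}_\ell(q/q')$ is $e_\ell$ plus an independent geometric variable. So, uniformly in the later parameters,
$$\limsup_N|\mathbb E_v\chi(q/q')|\le1/\ell+|\mathbb E_{e\le P_{k+1}}\chi'(\ell)^e|.$$
As $\ell$ can be taken arbitrarily large, the left side tends to $0$ as $P_{k+1}\to\infty$.

By dominated convergence and Fatou's lemma, the limit of $\mathbb E_vT_{q/q'}$ is the spectral projection onto the good characters. Its range lies in $L^2(\mathcal L_{ij})$, and it fixes that space. ∎

**Lemma 7.** *Let $g$ be bounded, with $\mathbb E[g\mid\mathcal Z]=0$. For $\mathsf g\in\mathsf G$ and finite nonempty $S\subset\mathsf U$,*
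$$\int\prod_{\mathsf u\in S}g(\xi_{Q_2\mathsf u\mathsf g})\,d\nu_0=0.$$

*Proof.* Fix a large $P$. The forms $Q_2\mathsf u(s)=(m+sn)n$ have a common factor, which drops out by invariance of $\mu$. We are left with
$$\mathbb E_v\int\prod_{i\le r}T_{L_{j_i}(v)}g_i\,d\mu .$$
Here $j_1<\dots<j_r=j$, the $L_{j_i}$ are linear, and the $g_i$ are translates of $g$. Fix $R,P_1,\dots,P_j$ and the conditions of level below $j$. Work in the ultraproduct along $N$, with $x$ in the Loeb space.

For $i<r$, project $(x,k)\mapsto g_i(T_kx)$ onto the σ-algebra generated by internal families of nilsequences in $k$. By (N1), the remainder has zero Gowers norms for almost every $x$. By (N2), it contributes nothing, whatever the remaining parameters are.

Approximate the projections in $L^1$ by uniformly bounded families of nilsequences. The error is uniform in the remaining parameters, because conditions of level at least $j$ leave $L_{j_i}(v)$ equidistributed at their primes. The indicators of the parallelogram and of the fixed congruences can be approximated by nilsequences as well.

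Take unimodular coordinates $(k,l)$ with $k=L_j(v)$. It remains to bound
$$\int\mathbb E_{k,l}\,g_r(T_kx)\,\Theta_x(k,l).$$
Here $\Theta_x$ is a nilsequence with fixed $Y$ and $\phi$, and $(k,l)$ ranges over a box of side $O(N)$. The conditions of level $j$ say $d\mid k$, where $d$ is the multiplier. The later conditions amount to a single congruence $l\equiv ck\pmod D$, where all primes of $D$ exceed $P_{j+1}$.

We claim that this last congruence can be dropped. Let $\Psi(k)$ and $\Psi'(k)$ be the averages of $\Theta_x$ over $l$ without and with it. Then $\mathbb E_{d\mid k}|\Psi-\Psi'|^2$ is an alternating sum of four averages of $\Theta_x(k,l)\overline{\Theta_x(k,l')}$ over sublattices of $\mathbb Z^3$. By (N3), there is a standard $M(x)$ such that an average of this kind depends only on the image of the lattice modulo $M(x)$. The least such $M(x)$ is measurable. If $P_{j+1}>M(x)$, the four images agree and the sum vanishes. This covers all $x$ outside a set of measure $o(1)$ as $P_{j+1}\to\infty$.

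Now fix $l$ and apply Lemma 5 to the average over $d$ and $k$. ∎

### 5.3 Shuffle

Represent $\mathsf g\in\mathsf G$ by a matrix congruent to the identity modulo $\varepsilon$. Let $\deg\mathsf g\in\mathbb Q$ be the coefficient of $\varepsilon$ in its lower left entry. This defines a homomorphism that vanishes on $\mathsf B$.

Consider two forms $\alpha m^2+\beta mn+\cdots$ and $\alpha'm^2+\beta'mn+\cdots$ with equal discriminants and $\alpha\alpha'\neq0$. The first is carried to the second by $\mathsf a(y)\mathsf u(s)$, where
$$y=\alpha/\alpha',\qquad s=(\beta'-\beta)/2\alpha'.\tag{5}$$
On $Q_1\mathsf G$ and $Q_3\mathsf G$ the leading coefficient is a unit, so each is a single $\mathsf B$-orbit. For $Q_2\mathsf g$ we have $\alpha\equiv\varepsilon\deg\mathsf g$ and $\beta\equiv1$ modulo $\varepsilon^2$. So the forms $Q_2\mathsf g$ with a given nonzero $\deg\mathsf g$ also make up a single $\mathsf B$-orbit.

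For $i\in\{1,3\}$, let $\mathsf T_i$ be the stabiliser of $Q_i$ in $\mathsf G$. It lies in the torus that fixes both roots of $Q_i$. By the above, every element of $\mathsf G$ is uniquely $\theta\mathsf b$, with $\theta\in\mathsf T_i$ and $\mathsf b\in\mathsf B$.

Let $\mathsf w=\begin{pmatrix}1&0\\\varepsilon&1\end{pmatrix}$, and let $\mathbb E_{\mathsf b}$ be a left-invariant mean on the solvable group $\mathsf B$. Define
$$\nu_{n+1}=\mathbb E_{\mathsf b}\,(\mathsf b\mathsf w)_*\nu_n .$$
For $n\ge1$, the measure $\nu_n$ is $\mathsf B$-invariant. Let $\Pi_n$ be its Pinsker algebra for $\mathsf U$.

**Lemma 8.** *Let $i\in\{1,3\}$. Let $q_1,\dots,q_r$ have the form $Q_k\mathsf g$ with $\deg\mathsf g\ge0$, and suppose that $Q_i,q_1,\dots,q_r$ have $2r+2$ distinct roots. Let $\theta$ run through distinct elements of $\mathsf T_i$ of one positive degree. Then, for bounded $f_j$ and $n\ge1$, every weak limit of $\prod_jf_j(\xi_{q_j\theta})$ in $L^2(\nu_n)$ is $\Pi_n$-measurable.*

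*Proof.* Fix one of the elements, $\theta_0$. By (5), we have $q_j\theta=q_j\theta_0\,\mathsf a(y_j)\mathsf u(s_j)$, with $\mathsf a(y_j)\mathsf u(s_j)\in\mathsf B$.

Let $\tau_j,\tau_j'$ be the roots of $q_j$. For the form $q_j\theta$, the quantities $1/\alpha'$ and $\beta'/\alpha'$ are proportional to the difference and the sum of $\theta^{-1}\tau_j$ and $\theta^{-1}\tau_j'$. So $y_j,s_j$ span the same space as these two functions of $\theta$.

On the torus, $\theta^{-1}\tau$ has a single pole, at the point where $\theta\infty=\tau$. These poles are distinct, so $1,y_j,s_j$ are linearly independent. Apply Proposition 1. ∎

A *cylinder function* is a finite sum of finite products of bounded functions of single coordinates.

**Lemma 9.** *Let $i\in\{1,3\}$. Let $f$ and the cylinder functions $\Phi_n$ be real and 1-bounded. Suppose that $|\int f(\xi_{Q_i})\Phi_n\,d\nu_n|\ge\delta$ for all $n$ in an infinite set $J$. Then there are arbitrarily large $m<n$ in $J$ such that*
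$$\Big|\int\Phi_m\cdot(\Phi_n\circ\theta)\,d\nu_m\Big|\ge\delta^2/4$$
*for infinitely many $\theta\in\mathsf T_i$ of degree $n-m$.*

*Proof.* Write $\mathsf b\mathsf w=\theta\mathsf b'$. For $n\ge1$, invariance under $\mathsf B$ gives $\nu_{n+1}=\mathbb E_\theta\,\theta_*\nu_n$, for a mean on the elements of $\mathsf T_i$ of degree 1. This mean vanishes on finite sets, since $\mathsf B\cap\mathsf w\mathsf B\mathsf w^{-1}$ has infinite index in $\mathsf B$.

Take more than $2/\delta^2$ large indices in $J$, the largest being $M$. Under the iterated mean $\mathbb E_{\theta_M}\cdots\mathbb E_{\theta_2}\int d\nu_1$, put $\Psi_n=\Phi_n(\theta_n\cdots\theta_2\xi)$. Every $\theta$ fixes $Q_i$, so each chosen $\Psi_n$ has correlation at least $\delta$ in modulus with the same function $f(\xi_{Q_i})$.

By Cauchy–Schwarz, some $m<n$ have $|\mathbb E\Psi_m\Psi_n|\ge\delta^2/2$. This expectation is the mean of the stated integral over $\theta=\theta_n\cdots\theta_{m+1}$. ∎

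**Proposition 3.** *Let $f_1,f_2,f_3$ be bounded, with $\mathbb E[f_2\mid\mathcal Z]=0$. Then $\int\prod_if_i(\xi_{Q_i})\,d\nu_n\to0$.*

*Proof.* Take the $f_i$ real and 1-bounded, and write $Z_i=f_i(\xi_{Q_i})$. Each $\nu_n$ lies in the closed convex hull of the translates of $\nu_0$. So Lemmas 7 and 3 give
$$\mathbb E[Z_2\mid\Pi_n]=0.\tag{6}$$
Suppose the integral has modulus at least $\delta$ infinitely often, and put $\delta_1=\delta^2/4$.

Apply Lemma 9 with $i=1$ and $\Phi_n=Z_2Z_3$. For each resulting $m$, keep infinitely many $\theta$ for which the integral has the same sign. Discard the finitely many for which $Q_2\theta$ or $Q_3\theta$ shares a root with $Q_2Q_3$. By Lemma 8, a weak limit $D_m$ of the functions $(Z_2Z_3)\circ\theta$ is $\Pi_m$-measurable. Choose a convex combination $D_m'$ of these functions with $\|D_m'-D_m\|_2<\delta_1^2/4$. Then, for infinitely many $m$,
$$\Big|\int Z_3\cdot Z_2D_m'\,d\nu_m\Big|\ge\delta_1.$$

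Apply Lemma 9 again, now with $i=3$ and $\Phi_m=Z_2D_m'$. Lemma 8 applies to each term of $\Phi_n$. We obtain some $m$, and a 1-bounded $\Pi_m$-measurable $D$, with $|\int Z_2D_m'D\,d\nu_m|\ge\delta_1^2/4$. Hence $\int Z_2D_mD\,d\nu_m\ne0$, contradicting (6). ∎

### 5.4 Reduce

Let $\lambda_p$ be a limit of the laws of $(x_1,x_2,x_3)=(\xi_{Q_1},\xi_{Q_2},\xi_{Q_3})$ under $\nu_n$. For every $P$, it lies in the closed convex hull of the laws of $(T_{r_1}x,T_{r_2}x,T_{r_3}x)$, where $r\in O_P^3$ is nonconstant and $F(p_1r_1,p_2r_2,p_3r_3)=0$. It has the following properties.

1. The coordinates $x_i,x_j$ agree on $\mathcal L_{ij}$ and are independent given it. This is Lemma 6.
2. In $\int f_1\otimes f_2\otimes f_3\,d\lambda_p$, we may replace $f_2$ by $\mathbb E[f_2\mid\mathcal Q]$. This follows from Propositions 3 and 2.
3. If $F$ is diagonal and $u:X\to\widehat{\mathbb Q}$ is local, then almost surely
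$$\sum_ia_ip_i^2\,u(x_i)=0.\tag{7}$$
Indeed, $u(T_{r_i}x)=r_i^2u(x)$ with probability tending to 1.

By properties 1 and 3, the $\mathcal Q$-data of $x_2$ is determined by the $\mathcal Q$-data of $x_1$ and $x_3$. By properties 1 and 2, we may therefore also replace $f_1$ and $f_3$ by their conditional expectations on $\mathcal Q\vee\mathcal L^+$.

Choose a countable $\mathbb Q$-space $\mathcal U$ of local maps to $\widehat{\mathbb Q}$ that generates $\mathcal Q$ together with $\mathcal L$. If $F$ is not diagonal, take $\mathcal U=0$. Write $e(u)$ for the function $x\mapsto e(u(x)(1))$. Let $U:X\to\widehat{\mathcal U}$ be the map whose coordinates are these functions. The compact group $\widehat{\mathcal U}$ is a $\mathbb Q$-vector space.

**Lemma 10.** *Given $\mathcal L$, the law of $U$ is Haar measure on a coset of a closed $\mathbb Q$-subspace $K$. Its law given $\mathcal L^+$ is the same.*

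*Proof.* We may assume that $F$ is diagonal. Condition $\lambda_p$ on the $\mathcal L^+$-data of $x_1$. The three terms of (7) are then pairwise independent. The moduli of their Fourier transforms satisfy $m_i=m_jm_k$, so they coincide and take values in $\{0,1\}$. Hence the three terms are Haar distributed on cosets of a single closed subgroup.

Under this conditioning, $U(x_2)$ has the law of $U$ given $\mathcal L$, and $U(x_1)$ has its law given $\mathcal L^+$. Call the corresponding subgroups $K$ and $K^+$. Then $a_1p_1^2K^+=a_2p_2^2K$ for every positive solution $p$.

The conic has a rational point with $y=0$, so $p_2/p_1$ can be made arbitrarily small $\ell$-adically. Comparing two solutions shows that $K$ is invariant under a rational number whose denominator is divisible by $\ell$. It is therefore invariant under $1/\ell$. So $K$ is a $\mathbb Q$-subspace and $K^+=K$. The two cosets coincide, since one lies inside the other. ∎

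### 5.5 Count

We show that, for some positive solution $p$,
$$\lambda_p\big(T_{p_1}^{-1}A\times T_{p_2}^{-1}A\times T_{p_3}^{-1}A\big)>0.\tag{8}$$
We use (4) only when $F$ is diagonal and $F(1,1,1)\neq0$. Put $\psi=\mathbb E[1_A\mid\mathcal Q]$ and $\psi^+=\mathbb E[1_A\mid\mathcal Q\vee\mathcal L^+]$.

**The case $F(1,1,1)=0$.** Take $p=(1,1,1)$ and condition on $\mathcal L^+$. By Lemma 10 and (7), the left side of (8) is the mean of
$$\int_K\int\psi^+(U)\,\psi(U+h)\,\psi^+\Big(U-\frac{a_2}{a_3}h\Big)\,dU\,dh.$$
The inner integral is nonnegative and continuous in $h$. At $h=0$ its mean is $\int(\psi^+)^2\psi\,d\mu>0$. This proves (8).

**The case $F(1,0,1)=0$.** Since $\Delta_2\ne0$, the function $y/x$ has a simple zero at $(1,0,1)$. So there is a rational parametrisation $p(t)=(1,t\rho(t),\sigma(t))$ with $\rho(0)=\sigma(0)=1$. Let $t>0$ tend to $0$ in $\mathbb R$ and in every $\mathbb Q_\ell$. Then $\rho\to1$, and $\sigma\to1$ inside $\Gamma_{13}$.

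By Lemma 10, on each fibre of $\mathcal L^+$ any two functions $e(u)$ are proportional or orthogonal. Enumerate $\mathcal U$ as $u_0=0,u_1,\dots$, and discard repetitions on each fibre. This gives a fibrewise orthogonal expansion $\psi^+=\sum_jc_je(u_j)$, with $\mathcal L^+$-measurable coefficients.

Put $w_j=\mathbb E[|c_j|^2\mid\mathcal L]$. Then $\sum_j w_j\le1$, and $w_0\ge\mathbb E[1_A\mid\mathcal L]^2$ is positive almost everywhere on $A$. With $\kappa=a_2/a_1$, define
$$D_t=\sum_jw_j\operatorname{Re}e(\kappa t^2u_j).$$
We claim that, uniformly for $0\le g\le1$,
$$\int1_A\otimes T_{t\rho}g\otimes T_\sigma1_A\,d\lambda_{p(t)}=\int D_t\cdot T_tg\,d\mu+o(1).\tag{9}$$

To prove this, replace $1_A$ by $\psi^+$ in both places. Expand the first copy, and the complex conjugate of the second. Truncating the expansions causes a uniformly small error, so it suffices to treat one pair of indices $j,k$.

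By locality, $T_\sigma(\bar c_ke(-u_k))=\bar c_ke(-\sigma^2u_k)+o(1)$ in $L^1$. In the diagonal case $a_3=-a_1$, so (7) reads
$$\sigma^2u(x_3)=u(x_1)+\kappa t^2\rho^2u(x_2).$$
Our term is therefore, up to $o(1)$, the integral of
$$\big[c_j\bar c_k\,e(u_j-u_k)\big](x_1)\cdot\big[e(-\kappa t^2\rho^2u_k)\,T_{t\rho}g\big](x_2).$$
By property 1, this vanishes for $j\ne k$. For $j=k$, locality of $u_j$ turns it into $\int w_j\,T_\rho\big(e(-\kappa t^2u_j)T_tg\big)+o(1)$. We may drop $T_\rho$ because $w_j$ is $\mathcal L$-measurable. This proves (9).

Suppose that $F$ is not diagonal, so that $D_t=w_0$. Let $\mathcal I$ be the invariant σ-algebra, and put $c=\int w_0\,\mathbb E[1_A\mid\mathcal I]>0$. By the mean ergodic theorem, there is a finite set $S\subset\mathbb N$ with $\mathbb E_{s\in S}\int w_0\,T_{st_0}1_A\ge c/2$ for all $t_0$. Let $t_0\to0$ and use (9) with $g=1_A$. This gives (8).

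Suppose that $F$ is diagonal and that (4) holds. Choose $c>0$ and $J$ such that
$$X_0=\Big\{w_0\ge2c,\ \sum_{j>J}w_j\le c\Big\}$$
has positive measure. By the Furstenberg–Sárközy theorem, there is $d_0$ with the following property. For any reals $\alpha_1,\dots,\alpha_J$, some $d\le d_0$ has $\|d^2\alpha_j\|\le1/(4L^2)$ for all $j$.

Given $t_0$ and $x\in X_0$, apply this with $\alpha_j=u_j(x)(\kappa t_0^2)$. Then $D_{idt_0}(x)\ge c$ for all $i\le L$. By (4), one such $i$ also has $T_{idt_0}x\in A$. So for some $t=st_0$ with $s\le Ld_0$, the set
$$X_1=\{D_t\ge c\}\cap T_t^{-1}A$$
has measure at least $\mu(X_0)/(Ld_0)$. Use (9) with $g=1_{T_tX_1}\le1_A$, and let $t_0\to0$. This gives (8).

## 6 Results

### 6.1 Richness

Let $\mathcal S$ be the set of positive projective solutions $r$ with $\mu(\bigcap_iT_{r_i}^{-1}A)>0$. Suppose that the encoded set is not rich. Then $\mathcal S$ has $o(H_n)$ points of height at most $H_n$, along some sequence $H_n\to\infty$. Choose $N_n\to\infty$ with $N_n^2=o(H_n)$, such that this count is still $o(N_n^2)$. Use this sequence for the seed.

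Fix all the other parameters, and fix $\mathsf g\in\mathsf G$. The solution $(p_i\,Q_i\mathsf g(v))_i$ has height $O(N_n^2)$, and it determines $v$ up to a scalar. The proportion of $v$ whose coordinates have gcd above $M$ is $O(1/M)$. So this solution lies in $\mathcal S$ with probability $o(1)$.

It follows that every translate of $\nu_0$ gives measure zero to the event in (8). So does $\lambda_p$, which is a contradiction. This proves the positive assertions of Theorems 1 and 2.

### 6.2 Obstructions

Suppose that Rado's condition fails. Take a prime $\ell$ larger than the sum of the absolute values of the coefficients of $F$, and colour each integer by its last nonzero digit in base $\ell$. Divide a monochromatic solution by its common power of $\ell$, and reduce modulo $\ell$. This shows that $F$ vanishes at a nonzero vector in $\{0,1\}^3$. That is impossible, as all $a_i\neq0$.

Suppose that $F$ is diagonal, with $s=a_1+a_2+a_3\ne0$. Put $\epsilon=1/(4\sum|a_i|)$. For every real $\alpha$, the set
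$$\{k:\|\alpha k^2-1/(2s)\|<\epsilon\}$$
contains no solution, since $\alpha F$ is within $1/4$ of $1/2$ modulo 1 on it. By Fatou's lemma, for some $\alpha$ this set has upper density at least $2\epsilon$ along a given Følner sequence. This completes the proofs of Theorems 1 and 2. ∎

### 6.3 Special Cases

**Corollary 1.** *The following hold unconditionally.*

1. *For $a,b,c\in\mathbb N$, the equation $a^2x^2+b^2y^2=c^2z^2$ is partition regular if and only if $a=c$, $b=c$ or $a^2+b^2=c^2$. It has a solution in distinct elements of every multiplicatively dense set if and only if $a^2+b^2=c^2$.*
2. *Every finite colouring has a colour class that contains multiples of a positive proportion of all primitive Pythagorean triples. In particular, $\mathrm{Ptn}(k)$ exists for every $k$.*
3. *Let $\theta\in(0,\pi)$ have rational cosine. Every finite colouring has a monochromatic integer triangle with angle $\theta$. Every multiplicatively dense set contains the sides of such a triangle if and only if $\theta\ne\pi/2$.*

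*Proof.* The forms $a^2x^2+b^2y^2-c^2z^2$ and $x^2+y^2-2xy\cos\theta-z^2$, cleared of denominators, are admissible with $\Delta_1$ and $\Delta_2$ squares. Only finitely many primitive solutions have two equal coordinates. Apply Theorem 1. The existence of $\mathrm{Ptn}(k)$ follows by compactness. ∎

## 7 Conclusions

We have classified partition and density regularity for all admissible conics with two square discriminants. This falls short of Rado's criterion for every equation $ax^2+by^2=cz^2$. When $ac$ or $bc$ is a square, and in particular when $a=c$ or $b=c$, Theorem 2 leaves only the two-point estimate of Conjecture 1. The equation $x^2+y^2=2z^2$ is not reached even conditionally, because Lemma 7 needs a variable that factors into linear forms. Finally, our proof uses compactness throughout and gives no explicit bound for $\mathrm{Ptn}(k)$.
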